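\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Cl{{\rm Cl}}
\def\Tr{{\rm Tr}}
\def\vol{{\rm vol}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\ff{{\mathfrak f}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\bz{{\bf z}}
\def\cB{{\mathcal B}}
\def\cO{{\mathcal O}}
\newtheorem{tthm}{Theorem}
\newtheorem{rrem}[tthm]{Remark}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\title{An unconditional bound on the average $7$-torsion in class groups of quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
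We prove that the $7$-torsion subgroup of the class group has average size $O_\epsilon(X^{2/7+\epsilon})$ over the quadratic fields of absolute discriminant at most $X$. The previous exponent was $5/16$, and $7$ is the first prime not reached by the conditional method of Shankar and Tsimerman. As a consequence, there are $O_\epsilon(X^{3/7+\epsilon})$ dihedral septic fields of absolute discriminant at most $X$.

The main new ingredient is a system of three equations attached to ideal classes of order $7$. Once four small variables are fixed, the system reduces to a single quadratic congruence on a lattice of rank three.
\end{abstract}

\section{Introduction}

\subsection*{History and main results}

Throughout, $D$ denotes the discriminant of a quadratic field, and $h_m(D)$ is the number of ideal classes of that field whose order divides $m$. For fixed $m$ one expects $h_m(D)\ll_\epsilon|D|^\epsilon$, whereas the class number formula only gives the exponent $\frac12$. Ellenberg and Venkatesh \cite{EV} lowered this to $\frac12-\frac1{2m}$ whenever the field has enough small split primes. Such primes are supplied by the recently announced quasi-Riemann hypothesis \cite{QRH}; see Frei, Sofos and Widmer \cite{FSW}. For $m=7$ the resulting exponent is $\frac37$.

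Shankar and Tsimerman \cite{ST} obtained the exponent $\frac14$ for $m\leq5$, assuming the refined Birch and Swinnerton-Dyer conjecture and the Riemann hypothesis for $L$-functions of elliptic curves. They require a curve $E/\Q$ with $E[m]\cong\Z/m\Z\oplus\mu_m$, and for $m=7$ there is none.

More is known on average over $D$. Davenport and Heilbronn \cite{DH} determined the mean of $h_3(D)$. For primes $\ell\geq5$, Heath-Brown and Pierce \cite{HBP}, building on work of Soundararajan \cite{So}, proved the bound
\begin{equation}\label{eqHBP}
\sum_{|D|\leq X}h_\ell(D)\ll_{\ell,\epsilon}X^{\frac32-\frac3{2\ell+2}+\epsilon}
\end{equation}
for negative $D$, and Chan and Koymans \cite{CK} proved it for positive $D$. For $\ell=7$ this says that the average is $O(X^{5/16+\epsilon})$. We know of no better estimate, even under the hypotheses of \cite{ST}. In this paper we prove the following.

\begin{tthm}\label{thMain}
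For every $\epsilon>0$, we have
$$\sum_{|D|\leq X}h_7(D)\ll_\epsilon X^{\frac97+\epsilon}.$$
In particular, $h_7(D)\leq|D|^{\frac27+\epsilon}$ for all $D$ outside a set of density zero.
\end{tthm}

The link between such averages and dihedral fields is due to Kl\"uners \cite{Kl}. It gives our second result.

\begin{tthm}\label{thDihedral}
The number of fields of degree $7$ and absolute discriminant at most $X$ whose Galois closure has dihedral Galois group of order $14$ is $O_\epsilon(X^{\frac37+\epsilon})$.
\end{tthm}

Here Malle's conjecture predicts the exponent $\frac13$, and \eqref{eqHBP} gives $\frac7{16}$.

\begin{rrem}{\rm
Two comments on the scope of these results are in order.
\begin{itemize}
\item[{\rm (a)}] The proofs are elementary and unconditional. In particular, they do not use \cite{QRH}.
\item[{\rm (b)}] Theorem \ref{thMain} falls short of extending the theorem of \cite{ST} to $m=7$. It gives no new bound for an individual field, and $\frac27$ exceeds $\frac14$ by $\frac1{28}$. The essential loss is the term $V^{1/2}$ in Lemma \ref{lemConic}, which we have not been able to reduce.
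\end{itemize}
}\end{rrem}

\subsection*{Method of proof}

The argument has four steps.
\begin{enumerate}
\item If $h_7(D)$ is large, then many products $\fp\fq$ of two small prime ideals have principal seventh power. This is the idea of \cite{EV}, in the form developed in \cite{HBP,FW,KT,CK}. It remains to count such products as $D$ varies.

\item In \cite{HBP} this is done through the equation $y^2-Dz^2=4(pq)^7$. We instead complete $\fa_1=\fp\fq$ to a triple of small ideals $\fa_1,\fa_2,\fa_3$, each equivalent to the square of the one before it in cyclic order. This replaces one relation of length seven by relations of length three, which are the kind described by Bhargava's cubes \cite{Bh}. Eliminating $D$ leaves the system
\begin{align*}
w_2w_3&=a_3xz_1+a_1z_2z_3,\\
w_3w_1&=a_1xz_2+a_2z_3z_1,\\
w_1w_2&=a_2xz_3+a_3z_1z_2,
\end{align*}
in which $|a_i|$ is the norm of $\fa_i$, and the integers $x,z_1,z_2,z_3$ are $O(|D|^{1/4})$.

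\item Fix $x,z_1,z_2,z_3$. Then $w=(w_1,w_2,w_3)$ lies in a lattice whose index is usually $|z_1z_2z_3|$, and it satisfies a quadratic congruence modulo $x^3+z_1z_2z_3$. Moreover, the line through $w$ already determines $D$.

\item We count these lines by covering the lattice with planes, on each of which the congruence becomes linear. Restricting to planes in this way is a familiar device from the work of Heath-Brown \cite{HB1,HB2}.
\end{enumerate}

\noindent Implied constants depend at most on $\epsilon$, whose value may change from line to line. We use the divisor bound freely. We also use the fact that, for $1\leq|x|\leq X$, there are $O(X^\epsilon)$ positive integers up to $X$ all of whose prime factors divide $x$. Indeed, their number is at most $X^\epsilon\prod_{p\mid x}(1-p^{-\epsilon})^{-1}$. The results we need from the geometry of numbers can be found in \cite{Ca}.

\section{Equations for ideal classes of order $7$}

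\subsection{Cycles of ideals}

Let $K=\Q(\sqrt D)\subset\C$, with nontrivial automorphism $\xi\mapsto\bar\xi$, norm $N$ and trace $\Tr$. Put
$$I(\xi):=(\xi-\bar\xi)/\sqrt D.$$
The map $I$ is $\Q$-linear with kernel $\Q$, and it takes $\cO_K$ to $\Z$. We have
\begin{equation}\label{eqNorm}
\Tr(\xi)^2-D\,I(\xi)^2=4N(\xi),
\end{equation}
and expanding both sides verifies Ptolemy's identity
\begin{equation}\label{eqPtolemy}
I(\xi\eta)I(\eta\zeta)=I(\xi\eta\zeta)I(\eta)+N(\eta)I(\xi)I(\zeta).
\end{equation}

Subscripts $i\in\{1,2,3\}$ will be read modulo $3$. By a {\it cycle} in $K$ we mean three nonzero integral ideals $\fa_i$ and three elements $\beta_i$ such that
$$(\beta_i)=\fa_i^2\,\bar\fa_{i+1}.$$
The class of $\fa_{i+1}$ is then the square of the class of $\fa_i$, so all three classes are killed by $7$. Define integers $a_i=\pm N(\fa_i)$, with signs chosen so that $N(\beta_i)=a_i^2a_{i+1}$, and set
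$$\gamma:=\frac{\beta_1\beta_2\beta_3}{a_1a_2a_3},\qquad
\omega_i:=\frac{\beta_{i+1}\beta_{i+2}}{a_{i+2}}=\frac{\gamma\bar\beta_i}{a_i},\qquad
\theta_i:=\frac{\gamma\beta_i}{a_{i+1}}.$$
Note that $N(\gamma)=a_1a_2a_3$. These elements are integral, because
\begin{equation}\label{eqIdeals}
(\gamma)=\fa_1\fa_2\fa_3,\qquad(\omega_i)=\bar\fa_i\fa_{i+1}^2\fa_{i+2},\qquad(\theta_i)=\fa_i^3\fa_{i+2}.
\end{equation}
The {\it coordinates} of the cycle are the $a_i$ together with the integers
$$x:=I(\gamma),\qquad z_i:=I(\beta_i),\qquad w_i:=I(\omega_i),\qquad u_i:=I(\theta_i).$$

\begin{proposition}\label{propEquations}
The coordinates of a cycle satisfy
\begin{align}
w_{i+1}w_{i+2}&=a_{i+2}xz_i+a_iz_{i+1}z_{i+2},\label{eqWW}\\
z_{i+1}u_i&=xw_{i+2}-z_iw_{i+1},\label{eqLin}\\
u_iw_i&=a_ix^2-a_{i+2}z_i^2,\label{eqUW}\\
x^2z_1^2D&=(a_2u_1+a_1w_1)^2-4x^2a_1^2a_2.\label{eqD}
\end{align}
\end{proposition}
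\begin{proof}
By cyclic symmetry, it is enough to check each of the first three identities for one value of $i$. Apply \eqref{eqPtolemy} with $(\xi,\eta,\zeta)$ equal in turn to
$$(\beta_1,\beta_2,\beta_3),\qquad(\beta_1,\beta_2,\beta_1\beta_3),\qquad(\beta_1,\gamma,\bar\beta_1).$$
Dividing by $a_2a_3$, $a_1a_2^2a_3$ and $a_1a_2$ respectively, we obtain \eqref{eqWW} for $i=2$, and \eqref{eqLin} and \eqref{eqUW} for $i=1$. Next, we have
$$a_2u_1+a_1w_1=I(\gamma\beta_1+\gamma\bar\beta_1)=x\,\Tr(\beta_1),$$
so \eqref{eqD} follows from \eqref{eqNorm} with $\xi=\beta_1$.
\end{proof}

\begin{remark}{\rm
For $D=-71$ there is a cycle with $\beta_1=\frac12(-3+\sqrt D)$, $\beta_2=-2+\sqrt D$ and $\beta_3=\frac12(-1+\sqrt D)$. It has $(a_1,a_2,a_3)=(2,5,3)$, $(x,z_1,z_2,z_3)=(-1,1,2,1)$ and $w_1=w_2=w_3=-1$.
}\end{remark}

From now on we write
$$\bz:=(x,z_1,z_2,z_3),\qquad n:=z_1z_2z_3,\qquad\Delta:=x^3+n.$$
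When $n\neq0$, equation \eqref{eqLin} says that $u_i=L_i(w)$, where $L_i$ is the linear form
$$L_i(v):=(xv_{i+2}-z_iv_{i+1})/z_{i+1}.$$
We also define the quadratic form
$$Q_\bz(v):=z_1z_2\,v_2v_3+x^2\,v_3v_1-xz_1\,v_1v_2.$$
When the three equations \eqref{eqWW} are substituted into $Q_\bz(w)$, the terms involving $a_2$ and $a_3$ cancel, and we find
\begin{equation}\label{eqQ}
Q_\bz(w)=a_1z_2\Delta.
\end{equation}

\begin{corollary}\label{corLine}
Consider cycles, in any quadratic field, with a given $\bz$ such that $xn\Delta\neq0$. For these cycles, the line $\Q w$ determines the pair $(D,a_1)$.
\end{corollary}
\begin{proof}
By \eqref{eqQ} and its cyclic permutations, each $a_i$ is a quadratic form in $w$ with coefficients depending only on $\bz$. Since $u_1=L_1(w)$, equation \eqref{eqD} expresses $D$ as a sextic form in $w$. So if a second cycle has vector $\lambda w$ with $\lambda\in\Q^\times$, then its field has discriminant $\lambda^6D$. The two fields are therefore equal. Hence $\lambda=\pm1$, and the two values of $a_1$ agree.
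\end{proof}

\subsection{Cycles with small coordinates}

Let $X$ be large, and put
$$Y:=X^{3/14},\qquad Z:=X^{1/4}.$$
We shall use the relations
\begin{equation}\label{eqYZ}
Y^{7/2}Z=Y^{7/3}Z^2=X,\qquad Y\leq Z,\qquad Y^2/Z\to\infty.
\end{equation}
We call $(D,p,q)$ a {\it torsion triple} if the following conditions hold:
\begin{itemize}
\item $X<|D|\leq2X$, and $p,q$ are distinct primes in $(Y,2Y]$ which split in $K$;
\item for some prime ideals $\fp\mid p$ and $\fq\mid q$, the ideal $(\fp\fq)^7$ has a generator $\alpha$ with $e^{-1}\leq|\alpha/\bar\alpha|\leq e$.
\end{itemize}

\begin{proposition}\label{propSizes}
For every torsion triple there is a cycle in $K$ with $\fa_1=\fp\fq$, each of whose coordinates is $O(\cdot)$ of the entry below it in the following table.
\begin{equation}\label{eqTable}
\begin{array}{c|ccc|ccc|ccc|ccc}
x&z_1&z_2&z_3&w_1&w_2&w_3&u_1&u_2&u_3&a_1&a_2&a_3\\ \hline
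\rule{0pt}{3ex}Y&\frac{Y^2}Z&Z&Y&YZ&YZ&Y^2&\frac{Y^3}Z&YZ&Z^2&Y^2&Z^2&Z^2
\end{array}
\end{equation}
\end{proposition}
\begin{proof}
Write $\|\xi\|=\max(|\xi|,|\bar\xi|)$. By Minkowski's theorem, there are nonzero elements $\beta\in\fa_1^2$ and $\theta\in\fa_1^3$ with $\|\beta\|\ll Y^2Z$ and $\|\theta\|\ll Y^3Z$. Define integral ideals $\fa_2,\fa_3$ by $(\beta)=\fa_1^2\bar\fa_2$ and $(\theta)=\fa_1^3\fa_3$, and define integers $a_i$ by
$$N(\alpha)=a_1^7,\qquad N(\beta)=a_1^2a_2,\qquad N(\theta)=a_1^3a_3.$$
Then $|a_1|=pq\asymp Y^2$ and $a_2,a_3\ll Z^2$. Put
$$\beta_1=\beta,\qquad\beta_2=\bar\beta^2\bar\theta/\bar\alpha,\qquad\beta_3=a_1\theta^2/\alpha.$$
These satisfy $(\beta_i)=\fa_i^2\bar\fa_{i+1}$ and $N(\beta_i)=a_i^2a_{i+1}$, so we have a cycle. Its remaining elements are $\gamma=\bar\beta\theta/a_1^2$ and
\begin{align*}
\omega_1&=\gamma\bar\beta/a_1,&\omega_2&=\beta_3\beta/a_1,&\omega_3&=a_1^2\bar\beta\bar\theta/\bar\alpha,\\
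\theta_1&=\theta,&\theta_2&=a_1\bar\beta^3/\bar\alpha,&\theta_3&=\gamma\beta_3/a_1.
\end{align*}
The table now follows from $|\alpha|\asymp|\bar\alpha|\asymp Y^7$ and $I(\xi)\ll\|\xi\|/Z^2$.
\end{proof}

Observe that \eqref{eqWW} and \eqref{eqLin} remain true if every coordinate is divided by its entry in \eqref{eqTable}.

\section{Quadratic congruences on lattices of rank three}

Our first lemma counts the lines on which a quadratic congruence has a small solution. We write $\tau(r)$ for the number of divisors of $r$.

\begin{lemma}\label{lemConic}
Let $\Lambda\subset\Z^3$ have finite index, let $\cB\subset[-W,W]^3$ be a symmetric convex body, and put $V=\vol(\cB)/[\Z^3:\Lambda]$. Let $r\geq1$ be odd, squarefree and prime to $[\Z^3:\Lambda]$. Let $Q$ be an integral ternary quadratic form which is nondegenerate modulo each prime factor of $r$. Then the number of lines through the origin containing a nonzero $v\in\Lambda\cap\cB$ with $r\mid Q(v)$ is
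$$\ll\tau(r)\Bigl(1+V^{1/2}+\frac{V\log(2+V)+W^2}r\Bigr).$$
\end{lemma}
\begin{proof}
We first consider a single rational plane $\Pi$. For each prime $p\mid r$, the lattice $\Lambda\cap\Pi$ reduces to a two-dimensional subspace of $(\Z/p\Z)^3$. The restriction of $Q$ to this subspace is not identically zero, so its zeros are covered by at most two lines. Hence the solutions of $r\mid Q(v)$ in $\Lambda\cap\Pi$ are covered by at most $\tau(r)$ sublattices of index $r$. A planar lattice of determinant $d$ has $O(1+\rho^2/d)$ primitive vectors of length at most $\rho$. It follows that, for any Euclidean norm, the solutions in $\Lambda\cap\Pi$ of length at most $\rho$ lie on
\begin{equation}\label{eqPlane}
\ll\tau(r)\Bigl(1+\frac{\rho^2}{r\det(\Lambda\cap\Pi)}\Bigr)
\end{equation}
lines through the origin.

Now choose a Euclidean norm $|\cdot|$ whose unit ball contains $\cB$ and is contained in $\sqrt3\,\cB$. In this norm the dual lattice $\Lambda^*$ has determinant $\asymp V$. Let $m_1,m_2,m_3\in\Lambda^*$ be independent vectors attaining its successive minima $\mu_1\leq\mu_2\leq\mu_3$. Then $\mu_1\mu_2\mu_3\asymp V$.

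If $\mu_1<1$, then $\Lambda\cap\cB$ lies in the single plane $\Pi=m_1^\perp$. We apply \eqref{eqPlane} with the standard norm, for which $\det(\Lambda\cap\Pi)\geq1$, and obtain $O(\tau(r)(1+W^2/r))$ lines.

Suppose instead that $\mu_1\geq1$, and let $v\in\Lambda\cap\cB$ be nonzero. The planar lattice $\Lambda^*\cap v^\perp$ has determinant $O(V)$, and so has a nonzero vector of length $O(V^{1/2})$. It also has a nonzero vector of length at most $2\mu_1\mu_2$: take $\langle m_2,v\rangle m_1-\langle m_1,v\rangle m_2$, or take $m_1$ if this is zero. Thus $v\in m^\perp$ for some primitive $m\in\Lambda^*$ with
$$1\leq|m|\ll R:=\min(V^{1/2},\mu_1\mu_2).$$
For $\rho\ll R$, the number of nonzero $m\in\Lambda^*$ with $|m|\leq\rho$ is
$$\ll\frac\rho{\mu_1}+\frac{\rho^2}{\mu_1\mu_2}+\frac{\rho^3}V\ll\rho.$$
So only $O(V^{1/2})$ vectors $m$ occur, and the sum of $1/|m|$ over them is $O(\log(2+V))$. Since $\det(\Lambda\cap m^\perp)=|m|\det\Lambda\asymp|m|/V$, the lemma follows on summing \eqref{eqPlane}, with $\rho=1$, over these $m$.
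\end{proof}

To apply Lemma \ref{lemConic} we must control $V$ even when the entries of $\bz$ are small or have common factors. The next lemma deals with both situations.

\begin{lemma}\label{lemLocal}
Let $F=\R$ or $\Q_p$, and give $F^3$ its usual measure. Suppose that $x,z_i\in F^\times$ and $w_i,u_i,a_i\in F$ satisfy \eqref{eqWW} and \eqref{eqLin}, with $|w_i|,|u_i|,|a_i|\leq C$ for some $C\geq1$. Then the set
$$\Omega=\{v\in F^3:\ |v_i|\leq C|w_i|\ \text{ and }\ |L_i(v)|\leq C\ \text{ for all }i\}$$
has measure $O_C(|n|^{1/2})$. If $F=\Q_p$ and $C=1$, its measure is at most $|n|^{1/2}$.
\end{lemma}
\begin{proof}
Let $M$ be the largest absolute value of the monomials
$$n,\qquad x^3,\qquad xz_iz_{i+2},\qquad z_i^2z_{i+2}\qquad(i=1,2,3).$$
Multiplying the three equations \eqref{eqWW} expresses $(w_1w_2w_3)^2$ as a sum of eight terms. Each is a cubic monomial in the $a_j$ times one of
$$x^3\cdot n,\qquad n^2,\qquad(xz_iz_{i+1})^2,\qquad(xz_iz_{i+1})(z_i^2z_{i+2}).$$
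Therefore $\vol(\Omega)\ll_C|w_1w_2w_3|\ll_CM$.

On the other hand, the six linear forms $v_i$ and $L_i$ are bounded on $\Omega$. Up to sign, the triples of forms
$$(v_1,v_2,v_3),\quad(L_1,L_2,L_3),\quad(v_i,v_{i+1},L_i),\quad(v_i,v_{i+2},L_i)$$
have the respective determinants
\begin{equation}\label{eqDets}
1,\qquad\frac{x^3-n}n,\qquad\frac{xz_iz_{i+2}}n,\qquad\frac{z_i^2z_{i+2}}n.
\end{equation}
One of these has absolute value $\gg M/|n|$, and so $\vol(\Omega)\ll_C|n|/M$. We conclude by multiplying the two bounds. If $F=\Q_p$ and $C=1$, the ultrametric inequality allows every implied constant above to be $1$.
\end{proof}

\section{Counting torsion triples}

This section is devoted to the following estimate.

\begin{proposition}\label{propCount}
The number of torsion triples is $O(X^{1+\epsilon}Y)$.
\end{proposition}

For each torsion triple, fix a cycle as in Proposition \ref{propSizes}. Since $|a_1|=pq$, it suffices to count the pairs $(D,a_1)$ arising from these cycles. We divide the cycles into three classes.

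\subsection{Degenerate cycles}

We call a cycle {\it degenerate} if $\gcd(a_1,a_2a_3)>1$ or $z_2=0$. Such cycles are counted by a standard argument, of the kind used in \cite{So,HBP}.

\begin{lemma}\label{lemRep}
Let $k$ be an integer with $0<|k|\leq X^2$. There are $O(X^{1/2+\epsilon})$ integers $D$ with $|D|\leq2X$ for which $y^2-Dz^2=k$ has an integer solution with $1\leq z\leq X^{1/2}$.
\end{lemma}
\begin{proof}
The square of $\gcd(y,z)$ divides $k$. So, at the cost of a factor $O(X^\epsilon)$, we may assume that $\gcd(y,z)=1$, and hence that $\gcd(k,z)=1$. Given $z$, the congruence $y^2\equiv k\pmod{z^2}$ then puts $|y|$ in one of $O(X^\epsilon)$ residue classes. The inequality $|y^2-k|\leq2Xz^2$ puts $|y|$ in an interval of length at most $2X^{1/2}z$. There are therefore $O(X^\epsilon(1+X^{1/2}/z))$ choices for $y$, and we sum over $z$.
\end{proof}

\begin{lemma}\label{lemDegenerate}
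Degenerate cycles give $O(X^{1+\epsilon}Y)$ pairs $(D,a_1)$. For every other cycle, the coordinates $x$, $z_i$, $w_i$ and $u_1$ are nonzero.
\end{lemma}
\begin{proof}
We first show that $z_1z_3\neq0$ in all cases. If $\beta_1\in\fa_1^2$ were rational, it would be a nonzero multiple of $(pq)^2>Y^4$. This contradicts $\beta_1\ll Y^2Z$ when $X$ is large. If $\beta_3$ were rational, then $N(\beta_3)=a_3^2a_1$ would be a square, which it is not.

There are $O(YZ^2)$ pairs $(a_1,a_2)$ with $a_1=\pm pq$ and $\gcd(a_1,a_2)>1$. By \eqref{eqNorm} for $\beta_1$ and Lemma \ref{lemRep}, each occurs with $O(X^{1/2+\epsilon})$ values of $D$. This gives $O(X^{1+\epsilon}Y)$ pairs $(D,a_1)$. The case $\gcd(a_1,a_3)>1$ is the same, with $\beta_3$ in place of $\beta_1$. If $z_2=0$, then $N(\beta_2)=a_2^2a_3$ is a square, and so $a_3$ is a square. This leaves $O(Y^2Z)=O(YZ^2)$ pairs $(a_1,a_3)$, and we again use $\beta_3$.

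Finally, suppose that $\gcd(a_1,a_2a_3)=1$. By \eqref{eqIdeals}, each of $\gamma,\omega_1,\omega_2,\omega_3,\theta_1$ has different valuations at $\fp$ and $\bar\fp$, so none of them is rational.
\end{proof}

\subsection{Exceptional cycles}

When $xn\neq0$, let $n'$ be the largest positive divisor of $n$ which is prime to $x$. By \eqref{eqTable}, we have $x\ll Y$ and $n,\Delta\ll Y^3$. The pair $(x,n')$ determines $n$, and hence $\bz$, up to $O(X^\epsilon)$ possibilities. We call a nondegenerate cycle {\it exceptional} if $n'\leq Y^{1/3}$, and {\it generic} otherwise.

\begin{lemma}\label{lemExceptional}
Exceptional cycles give $O(X^{1+\epsilon}Y)$ pairs $(D,a_1)$.
\end{lemma}
\begin{proof}
There are $O(X^\epsilon Y^{4/3})$ choices for $\bz$ and $O(Y^2Z^2)$ choices for $(a_1,a_3)$. By \eqref{eqUW}, these determine the nonzero integer $u_1w_1$, leaving $O(X^\epsilon)$ choices for $(u_1,w_1)$. From \eqref{eqWW} we obtain
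$$(a_1xz_2+a_2z_3z_1)(a_2xz_3+a_3z_1z_2)=w_1^2(a_3xz_1+a_1z_2z_3).$$
This is a quadratic equation for $a_2$ with leading coefficient $xz_1z_3^2\neq0$. Once $a_2$ is known, \eqref{eqD} gives $D$. The total is $O(X^\epsilon Y^{10/3}Z^2)$, which is $O(X^{1+\epsilon}Y)$ by \eqref{eqYZ}.
\end{proof}

\subsection{Generic cycles}

A generic cycle has $n'>1$, so $n\neq-x^3$ and $\Delta\neq0$. Let $r$ be the product of the primes which divide $\Delta$ but not $2x$.

\begin{lemma}\label{lemGeneric}
The number of pairs $(D,a_1)$ given by generic cycles with a fixed $\bz$ is
$$\ll X^\epsilon\Bigl(1+\frac{Y^{5/4}Z}{(n')^{1/4}}+\frac Xr\Bigr).$$
\end{lemma}
\begin{proof}
Let $W_i$ be the power of $2$ with $W_i/2<|w_i|\leq W_i$. Let $d_i$ be the largest positive divisor of $w_i$ all of whose prime factors divide $x$. There are $O(X^\epsilon)$ possibilities for these six numbers, and we fix one which occurs for some generic cycle.

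Let $U_1,U_2,U_3$ be the entries below $u_1,u_2,u_3$ in \eqref{eqTable}, and let $C\geq2$ be an admissible implied constant in Proposition \ref{propSizes}. The vectors $w$ under consideration lie in $\Lambda\cap\cB$, where
\begin{align*}
\Lambda&=\{v\in\Z^3:\ d_i\mid v_i\ \text{ and }\ L_i(v)\in\Z\ \text{ for all }i\},\\
\cB&=\{v\in\R^3:\ |v_i|\leq W_i\ \text{ and }\ |L_i(v)|\leq CU_i\ \text{ for all }i\}.
\end{align*}
Choose one of these cycles. Dividing its coordinates by their entries in \eqref{eqTable} and applying Lemma \ref{lemLocal} over $\R$, we obtain
$$\vol(\cB)\ll Y^4Z^2\,(|n|/Y^3)^{1/2}.$$
For a prime $p\mid x$, the same lemma applied to the unscaled coordinates shows that $\Lambda\otimes\Z_p$ has measure at most $|n|_p^{1/2}$. For a prime $p\mid n'$, the integer $x^3-n$ is a $p$-adic unit, so the second determinant in \eqref{eqDets} shows that the measure is at most $|n|_p$. For $p\nmid xn$ we have $\Lambda\otimes\Z_p=\Z_p^3$. Hence $[\Z^3:\Lambda]\geq(|n|n')^{1/2}$, and
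$$V:=\frac{\vol(\cB)}{[\Z^3:\Lambda]}\ll\frac{Y^{5/2}Z^2}{(n')^{1/2}}.$$
Since $n'>Y^{1/3}$, it follows from \eqref{eqYZ} that $V\ll X$.

A prime factor of $r$ divides $x^3+n$ but not $2x$, so it does not divide $2xn$. Thus $r$ is prime to $[\Z^3:\Lambda]$, and $Q_\bz$ is nondegenerate modulo each prime factor of $r$. By \eqref{eqQ} we have $r\mid Q_\bz(w)$. We may therefore apply Lemma \ref{lemConic} with $W\ll YZ$, so that $W^2\ll X$. This gives the stated bound for the number of lines $\Q w$, and Corollary \ref{corLine} completes the proof.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{propCount}:}
By Lemmas \ref{lemDegenerate} and \ref{lemExceptional}, it remains to sum the bound of Lemma \ref{lemGeneric} over $\bz$. Fix one of the $O(Y)$ values of $x$. Each value of $n'$, and each value of $\Delta$, then comes from $O(X^\epsilon)$ values of $\bz$. There are $O(Y^3)$ values of $n'$, and the sum of $(n')^{-1/4}$ over them is $O(Y^{9/4})$. Also,
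\begin{align*}
\sum_{0<|\Delta|\ll Y^3}\frac1r
&\ll X^\epsilon\sum_{\Delta\geq1}\frac1{r\Delta^\epsilon}\\
&\leq X^\epsilon\prod_{p\mid2x}(1-p^{-\epsilon})^{-1}\prod_p\Bigl(1+\frac1{p(p^\epsilon-1)}\Bigr)\ll X^{2\epsilon}.
\end{align*}
So the generic cycles give
$$\ll X^\epsilon\,Y\,(Y^3+Y^{7/2}Z+X)$$
pairs $(D,a_1)$. By \eqref{eqYZ}, this is $O(X^{1+\epsilon}Y)$. $\Box$

\section{Proofs of Theorems \ref{thMain} and \ref{thDihedral}}

For $X<|D|\leq2X$, let $P(D)$ be the number of primes in $(Y,2Y]$ which split in $K$, and let $S(D)$ be the number of torsion triples with first entry $D$. The following lemma is essentially \cite[Proposition 2.1]{HBP} for $D<0$, and its analogue for $D>0$ is in \cite[\S2]{CK}. We include the short proof.

\begin{lemma}\label{lemEV}
If $P(D)>0$, then
$$h_7(D)\ll X^{1/2}\log X\,\Bigl(\frac1{P(D)}+\frac{S(D)}{P(D)^2}\Bigr).$$
\end{lemma}
\begin{proof}
Let $h$ be the class number of $K$. Let $R$ be the regulator if $D>0$, and put $R=1$ if $D<0$. Then $R\gg1$, and the class number formula gives $hR\ll X^{1/2}\log X$.

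Fix an ideal $\fb$ in each of the $h/h_7(D)$ classes which are seventh powers. For each split prime $p\in(Y,2Y]$, choose $\fp\mid p$ and write $\fp^7=(\xi_p)\fb$. After multiplying $\xi_p$ by a unit, we may assume that $0\leq\log|\xi_p/\bar\xi_p|<2R$. Sort the primes into boxes according to $\fb$ and the integer part of this logarithm. The number of boxes is $B\ll hR/h_7(D)$.

If $p\neq q$ lie in the same box, then $\alpha=q^7\xi_p/\xi_q$ generates $(\fp\bar\fq)^7$ and satisfies $e^{-1}\leq|\alpha/\bar\alpha|\leq e$. Thus $(D,p,q)$ is a torsion triple. The Cauchy--Schwarz inequality now gives $P(D)^2\leq B\,(P(D)+S(D))$, and the lemma follows.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thMain}:}
It suffices to bound the sum over $X<|D|\leq2X$ for large $X$. Let $P\asymp Y/\log Y$ be the number of primes in $(Y,2Y]$. For two distinct such primes, the character $\bigl(\frac\cdot{pq}\bigr)$ has sum $O(Y^2)$ over any interval. Since $Y^3\leq X$, we obtain
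$$\sum_{\substack{d\in\Z\\|d|\leq2X}}\Bigl(\sum_{Y<p\leq2Y}\Bigl(\frac dp\Bigr)\Bigr)^2\ll XP+P^2Y^2\ll XP.$$
Hence the inner sum has absolute value at most $P/2$ for all but $O(X/P)$ values of $d$. Only $O(1)$ primes in $(Y,2Y]$ divide a given $D$. It follows that $P(D)\geq P/5$ for all but $O(X/P)$ discriminants.

For those exceptions we use $h_7(D)\ll X^{1/2}\log X$. For the other discriminants we use Lemma \ref{lemEV} and Proposition \ref{propCount}. Altogether,
$$\sum_{X<|D|\leq2X}h_7(D)\ll X^{1/2}\log X\,\Bigl(\frac XP+\frac{X^{1+\epsilon}Y}{P^2}\Bigr)\ll\frac{X^{3/2+2\epsilon}}Y=X^{9/7+2\epsilon}.$$
The assertion about a set of density zero follows from Markov's inequality. $\Box$

\medskip

\noindent\textbf{Proof of Theorem \ref{thDihedral}:}
We follow \cite{Kl}. Let $F$ be a field counted by the theorem. Its Galois closure is a cyclic extension of degree $7$ of a quadratic field $K$, with a conductor $\ff$ satisfying $\ff=\bar\ff$. The permutation representation attached to $F$ is the sum of the trivial representation and three representations induced from characters of $K$ of conductor $\ff$. So the absolute discriminant of $F$ is $(|D|N(\ff))^3$, and $|D|N(\ff)\leq X^{1/3}$.

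By class field theory, the number of such extensions with given $D$ and $\ff$ is at most
$$h_7(D)\cdot\#(\cO_K/\ff)^\times[7]\ll X^\epsilon h_7(D).$$
An integral ideal equal to its conjugate is a rational integer times a product of distinct ramified primes. Given $D$, there are therefore $O(X^\epsilon(X^{1/3}/|D|)^{1/2})$ choices for $\ff$. By Theorem \ref{thMain} and partial summation, the number of fields $F$ is
$$\ll X^{1/6+\epsilon}\sum_{|D|\leq X^{1/3}}\frac{h_7(D)}{|D|^{1/2}}\ll X^{\frac16+\frac13\cdot\frac{11}{14}+2\epsilon}=X^{3/7+2\epsilon}.\qquad\Box$$

\end{document}
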